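\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}{Problem}
\newtheorem{defi}{Definition}

\newcommand\Z{{\mathbb{Z}}}
\newcommand\CC{{\mathcal{C}}}
\newcommand\FF{{\mathcal{F}}}
\newcommand\sh{{\rm sh}}

\title{On $3$-coloring graphs of diameter two: winding numbers, odd cycles, and the threshold of hardness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the $3$-colorability of $n$-vertex graphs of diameter two can be decided in time $n^{O(\log^2n)}$. Hence this problem is not NP-complete, unless every problem in NP can be solved in quasi-polynomial time. More generally, for every odd $q\ge3$ we find the diameter at which the homomorphism problem to the cycle $C_q$ becomes hard. It is solvable in time $n^{O(\log^2n)}$ for graphs of diameter at most $q-1$, even with lists, and it is NP-complete for graphs of diameter at most $q$. The main step is to carry a winding number through a sequence of layers, which resembles an argument of Simonyi and Tardos for $4$-chromatic Schrijver graphs. For three colors it shows that a graph of diameter two in which $m$ vertices can be precolored arbitrarily has $2^{\Omega(m)}$ vertices.
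\end{abstract}

\section{Introduction}

Most coloring problems remain hard when the diameter of the input is bounded. Adding a vertex adjacent to all others shows that $4$-colorability is NP-complete for graphs of diameter two, and Mertzios and Spirakis \cite{MeS} proved that $3$-colorability is NP-complete for graphs of diameter three. The case of three colors and diameter two is a well-known open problem, see for example \cite{BFGP,MeS,DPR,P}. Mertzios and Spirakis solved it in time $2^{O(\sqrt{n\log n})}$, where $n$ is the number of vertices. D\k{e}bski, Piecyk and Rz\k{a}\.zewski \cite{DPR} improved this to $2^{O(n^{1/3}\log^2n)}$, the best bound we know of. Many NP-complete problems have algorithms with such running times, so these results left it open whether the problem is NP-complete.

A $3$-coloring is a homomorphism to the shortest odd cycle, and Piecyk \cite{P} studied the same question for the longer ones. Here the gap between the easy and the hard diameters grows with the length of the cycle. We will treat all odd cycles together.

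We first fix our notation. Graphs are finite and simple, $n\ge2$ is the number of vertices of the input graph $G$, and logarithms are binary. Throughout the paper $q=2k+1\ge3$ is a fixed odd number, and all constants may depend on it. The cycle $C_q$ has vertex set $\Z_q$, with $x$ adjacent to $x\pm1$. Its vertices are called \emph{colors}. A walk may repeat vertices and edges, and its length is the number of its steps.

\begin{defi}
A \emph{$C_q$-coloring}, or simply a \emph{coloring}, of $G$ is a map $f:V(G)\to\Z_q$ with $f(u)-f(v)=\pm1$ for every edge $uv$. If a \emph{list} $L(v)\subseteq\Z_q$ is given for every vertex, then an \emph{$L$-coloring} is a coloring with $f(v)\in L(v)$ for all $v$. \emph{List $C_q$-coloring} is the problem of deciding, given $G$ and $L$, whether an $L$-coloring exists.
\end{defi}

\begin{thm} (Piecyk \cite{P})
For $k\ge2$, $C_{2k+1}$-colorability is decidable in polynomial time for graphs of diameter at most $k+1$, and it is NP-complete for graphs of diameter at most $2k+2$.
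\end{thm}

For diameters slightly above $k+1$ she gave subexponential algorithms. Our two main results cover all diameters.

\begin{thm}\label{thm:main}
For every odd $q\ge3$, list $C_q$-coloring can be solved deterministically in time $n^{O(\log^2n)}$ for graphs of diameter at most $q-1$. In particular, this holds for the $3$-colorability of graphs of diameter two.
\end{thm}

\begin{thm}\label{thm:hard}
For every odd $q\ge3$, $C_q$-colorability is NP-complete for graphs of diameter at most $q$.
\end{thm}

\begin{cor}
Assume that some problem in NP cannot be solved in time $2^{(\log n)^{O(1)}}$. Then $C_q$-colorability is NP-complete for graphs of diameter at most $d$ if and only if $d\ge q$.
\end{cor}

The assumption follows from the Exponential Time Hypothesis. We do not obtain a polynomial algorithm, and whether one exists remains open.

Our main step resembles the proof by Simonyi and Tardos \cite{ST} that the Schrijver graphs ${\rm SG}(2m+2,m)$ are not $3$-colorable (see also Mohar and Seymour \cite{MoS}). They cut these graphs into layers, with consecutive layers joined by quadrangles. A $3$-coloring has winding number zero on every quadrangle, so the winding number passes unchanged from the first layer to the last. In a graph of small diameter we can build such layers ourselves, out of shortest paths, and we can do so in many ways. The winding numbers then force the last layers to be pairwise different, and this makes the graph large.

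Section~\ref{sect:wind} introduces the winding number and the lists for which the problem is easy. In Section~\ref{sect:alg} we derive Theorem~\ref{thm:main} from a lemma saying that only $O(\log n)$ vertices can use difficult lists independently. That lemma is proved in Section~\ref{sect:free}. A reader interested only in three colors may stop after Section~\ref{sect:layers}. Theorem~\ref{thm:hard} is proved in Section~\ref{sect:hard}, and Section~\ref{sect:open} lists two open problems.

Several other ingredients are also known. The reduction of lists of size two to 2-SAT was used by Edwards \cite{E}, and local consistency is a standard tool in constraint satisfaction, see \cite{FV}. Our branching rule adapts the halving of the number of shattered sets used by Alon, Hanneke, Holzman and Moran \cite{AHHM} in learning theory. Lemma~\ref{lem:split} is a form of a lemma of Kerr and Li \cite{KL}. The case $q=3$ of Theorem~\ref{thm:hard} is the result of \cite{MeS} mentioned above, and the rows and columns in our reduction are modeled on theirs. What is new is the bound in Lemma~\ref{lem:free}, the algorithm it yields, and the hardness at diameter $q$ for $q\ge5$.

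\section{Winding numbers and narrow lists}\label{sect:wind}

The following definition is taken from \cite{ST}, where $q=3$.

\begin{defi}
Let $f$ be a coloring. For an edge traversed from $u$ to $v$ let $W_f(u,v)\in\{-1,1\}$ be congruent to $f(v)-f(u)$ modulo $q$. For a walk $P$ let $W_f(P)$ be the sum of these integers over the steps of $P$. If $P$ is closed, then $W_f(P)/q$ is its \emph{winding number}.
\end{defi}

If $P$ has length $\ell$ and goes from $u$ to $v$, then
$$|W_f(P)|\le\ell,\qquad W_f(P)\equiv\ell\pmod 2,\qquad W_f(P)\equiv f(v)-f(u)\pmod q.$$

\begin{lemma}\label{lem:short}
Let $f$ be a coloring and $P$ a walk of length $\ell$ from $u$ to $v$.
\begin{enumerate}
\item If $w\equiv f(v)-f(u)$ modulo $q$, $w\equiv\ell$ modulo $2$ and $|w|+\ell<2q$, then $W_f(P)=w$.
\item If $f(u)=f(v)$ and $\ell<q$, then $\ell$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
In part 1 the number $W_f(P)-w$ is divisible by $2q$ and has absolute value less than $2q$. In part 2 the number $W_f(P)$ is divisible by $q$ and has absolute value less than $q$, so it is zero.
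\end{proof}

Thus an even closed walk shorter than $2q$ has winding number zero. For $q=3$ this is the statement about quadrangles used in \cite{ST}. Note also that along a walk of length $q-1$ from color $x+1$ to color $x$ the color increases by one in every step.

\begin{defi}
A nonempty set $A\subseteq\Z_q$ cuts $C_q$ into $|A|$ arcs of total length $q$. Let $r(A)$ be the number of those arcs that have odd length. We call $A$ \emph{narrow} if $r(A)=1$ and \emph{wide} otherwise.
\end{defi}

The number $r(A)$ is odd. List the integers whose residue lies in $A$ in increasing order, and call a maximal run of terms of equal parity a \emph{block} of $A$. Adding $q$ moves each block $r(A)$ blocks ahead. A wide set contains a wide triple: take one element from each of three consecutive blocks. For $q=3$ the only wide set is $\Z_3$.

\begin{lemma}\label{lem:narrow}
If all lists are narrow, then list $C_q$-coloring can be solved in polynomial time.
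\end{lemma}

\begin{proof}
Let $H(v)$ be a block of $L(v)$ consisting of even integers. It contains one representative of each color in $L(v)$ and lies in an interval of length at most $q-1$. We have to choose $x_v\in H(v)$ so that for every edge $uv$ the even number $x_u-x_v$ is of the form $c\pm1$, with $c$ an odd multiple of $q$.

For a fixed edge the possible values of $x_u-x_v$ lie in an interval of length at most $2q-2$. If no pair $(x_u,x_v)$ is allowed, we reject. If all allowed pairs belong to the same $c$, then the constraint is $c-1\le x_u-x_v\le c+1$. Otherwise two allowed differences are at least $2q-2$ apart. They are then the two extreme values of $x_u-x_v$, and the only allowed pairs are $(\min H(u),\max H(v))$ and $(\max H(u),\min H(v))$.

Introduce a Boolean variable for each statement $x_v\ge h$ with $h\in H(v)$. The relations among the variables of one vertex are clauses of size at most two. An inequality $x_u-x_v\le b$ is the conjunction of the implications $x_u\ge h\Rightarrow x_v\ge h-b$. The exceptional constraint is the conjunction of
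$$x_u>\min H(u)\Rightarrow x_u=\max H(u),$$
$$x_u=\max H(u)\Rightarrow x_v=\min H(v),\qquad x_u=\min H(u)\Rightarrow x_v=\max H(v).$$
So we have an instance of 2-SAT.
\end{proof}

\section{The algorithm}\label{sect:alg}

Our aim is to branch until all lists are narrow. To measure progress we need a computable substitute for the statement that a precoloring extends to the whole graph.

\begin{defi}
Given $G$, $L$ and a positive integer $K$, let $\CC_K(G,L)$ be the largest family of $L$-colorings of induced subgraphs on at most $K$ vertices such that
\begin{enumerate}
\item every restriction of a member is a member, and
\item every member can be extended, within the family, to any set of at most $K$ vertices containing its domain.
\end{enumerate}
For a nonempty $A\subseteq\Z_q$, a set $S$ of vertices is \emph{$A$-free} if every map $S\to A$ belongs to $\CC_K(G,L)$.
\end{defi}

The family is found in time $n^{O(K)}$ by starting from all these partial colorings and repeatedly discarding those that violate one of the conditions. If $G$ has an $L$-coloring, then the family is not empty. It can only shrink when the lists shrink.

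Here is the bound behind Theorem~\ref{thm:main}. We postpone its proof to the next section.

\begin{lemma}\label{lem:free}
There is a constant $c\ge1$ with the following property. If $G$ has diameter at most $q-1$ and $A$ is wide, then, whatever $L$ and $K$ are, there is no $A$-free set $S$ with $c\log n\le|S|\le K/q$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main} using Lemma~\ref{lem:free}]
Let $N=\lceil c\log n\rceil$ and $K=q^3N$. A \emph{system} for $L$ is a set $S$ of vertices, together with a wide triple $A_v$ for each $v\in S$, such that every map $f$ on $S$ with $f(v)\in A_v$ for all $v$ belongs to $\CC_K(G,L)$. By Lemma~\ref{lem:free} no triple is used $N$ times in a system, so every system has fewer than $K$ vertices.

Let $\Phi(L)$ be the number of systems, including the empty one when $\CC_K(G,L)$ is not empty. Then $\Phi(L)\le n^{O(\log n)}$, and $\Phi(L)$ can be computed in time $n^{O(\log n)}$. It does not increase when the lists shrink.

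The algorithm is recursive. If $\Phi(L)=0$, there is no $L$-coloring and we reject. Otherwise no list is empty. If all lists are narrow, we apply Lemma~\ref{lem:narrow}. In the remaining case we choose a vertex $v$ and a wide triple $A\subseteq L(v)$. For $a\in A$ let $L_a$ be obtained from $L$ by changing the list of $v$ to $\{a\}$. We claim that
\begin{equation}\label{eq:halve}
\sum_{a\in A}\Phi(L_a)\le2\Phi(L).
\end{equation}
Write $\Phi(L)=\Phi'+\Phi''$, where $\Phi'$ counts the systems avoiding $v$. A system for $L_a$ avoids $v$ and is also a system for $L$. Suppose it is a system for all three $L_a$. As it has fewer than $K$ vertices, each of its maps extends to $v$ within $\CC_K(G,L_a)$, and the extension gives $v$ the color $a$. So adding $v$ with the triple $A$ yields a system for $L$. Thus at most $\Phi''$ systems are counted three times on the left of (\ref{eq:halve}), and the sum is at most $2\Phi'+\Phi''$. This proves the claim.

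We pick $a\in A$ with $\Phi(L_a)\le\frac23\Phi(L)$ and make two recursive calls: one for $L_a$, and one with $a$ deleted from $L(v)$. We accept if either call does. This is clearly correct.

Every call shortens a list, so a branch of the recursion has at most $qn$ steps. Calls of the first kind multiply $\Phi$ by at most $2/3$, so a branch contains at most $D=O(\log^2n)$ of them. A branch is determined by the positions of these calls, hence there are at most $(qn+1)^D$ branches. The work at each step takes time $n^{O(\log n)}$, and the total is $n^{O(\log^2n)}$.
\end{proof}

\section{Free sets}\label{sect:free}

In this section we prove Lemma~\ref{lem:free}. The following notion saves us from keeping track of constants.

\begin{defi}
A nonempty set $A\subseteq\Z_q$ is \emph{abundant} if for every $c$ there are a graph $G$ of diameter at most $q-1$, lists $L$, an integer $K$ and an $A$-free set $S$ with $c\log n\le|S|\le K/q$.
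\end{defi}

Translates and nonempty subsets of abundant sets are abundant. As $\Z_q$ has finitely many subsets, Lemma~\ref{lem:free} says that no wide set is abundant. In Section~\ref{sect:layers} we prove this for certain periodic sets. In Sections~\ref{sect:closure} and \ref{sect:rigid} we reduce the general case to that one.

\subsection{Periodic sets are not abundant}\label{sect:layers}

\begin{lemma}\label{lem:layers}
Let $q=rt$ with $r\ge3$, and let $B=\{0,1\}+t\Z_q$. If $G$ has diameter at most $q-1$ and has a $B$-free set of size $2rm+2\le K/q$, then $n\ge2^m$. Consequently, $B$ is not abundant.
\end{lemma}

\begin{proof}
Both $r$ and $t$ are odd. Divide the free set into two vertices $y_0,u_0$ and $2m$ ordered groups $U_{i,0},U_{i,1}$ ($1\le i\le m$) of $r$ vertices each. For a word $\omega\in\{0,1\}^m$ let $u_1,\dots,u_{rm}$ list the vertices of $U_{1,\omega_1},\dots,U_{m,\omega_m}$ in order.

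For $j=0,\dots,rm$ we choose a walk $P_j$ of length exactly $q-1$ from $y_j$ to $u_j$, and we let $y_{j+1}$ be the vertex it reaches after $t$ steps. The part of $P_j$ from $y_{j+1}$ to $u_j$ is its \emph{tail} $T_j$. It has odd length $q-1-t$. The walks belonging to any two words cover at most $2q(rm+1)\le K$ vertices. So every assignment of colors from $B$ to $y_0$ and to the vertices $u_j$ of two words extends to a coloring of their walks.

We must check that $P_j$ exists, once $P_0,\dots,P_{j-1}$ are chosen. Give $y_0$ the color $1$, give $u_l$ the color $lt$ for $l<j$, and give $u_j$ the color $1+jt$. Extend this to the walks already chosen and to a shortest path from $y_j$ to $u_j$, which has at most $q$ vertices. If $l<j$ and $y_l$ has color $1+lt$, then the color increases in every step of $P_l$, so $y_{l+1}$ has color $1+(l+1)t$. Hence $y_j$ and $u_j$ get the same color. By part 2 of Lemma~\ref{lem:short} their distance is even, and going back and forth on an edge gives a walk of length $q-1$.

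Now let $f$ be any coloring of the walks of a word. The number $e_j=W_f(T_j)$ is odd, and we call its sign the $j$th \emph{sign}. It obeys two rules.

\begin{enumerate}
\item[(a)] If $f(u_{j+1})=f(u_j)$, then the $(j+1)$st sign is opposite to the $j$th.
\item[(b)] If the $j$th sign is $\varepsilon\in\{-1,1\}$ and $f(u_{j+1})=f(u_j)+\varepsilon t$, then the $(j+1)$st sign is also $\varepsilon$.
\end{enumerate}

To see these, we may assume by symmetry that $1\le e_j\le q-1-t$. The walks $T_j$ and $P_{j+1}$ start at the same vertex. In case (a), Lemma~\ref{lem:short} gives $W_f(P_{j+1})=e_j-q\le-t-1$. In case (b) it gives $W_f(P_{j+1})=e_j+t\ge t+1$. Removing the first $t$ steps of $P_{j+1}$ changes the sum by at most $t$, and both rules follow.

We claim that the last vertex $y_{rm+1}$ is different for different words. Let $\omega_i=0$ and $\omega'_i=1$, and put $\varepsilon=(-1)^{i-1}$. Give $y_0$ the color $1$, give the vertices of $U_{i,1}$ the colors
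$$\varepsilon t,\ 2\varepsilon t,\ \dots,\ r\varepsilon t=0$$
in order, and give all other vertices $u_j$ of the two words the color $0$. Extend this to a coloring $f$ of the walks of both words.

For both words $W_f(P_0)=q-1$, so the initial sign is positive. Every group ends in color $0$. Since $r$ is odd, rule (a) shows that passing through a group colored entirely $0$ reverses the sign. The word $\omega'$ therefore arrives at $U_{i,1}$ with sign $\varepsilon$, and by rule (b) it leaves that group with the same sign. Thus the last sign is $(-1)^m$ for $\omega$ and $(-1)^{m-1}$ for $\omega'$.

The two last tails have the same length, which is less than $q$, and both end in color $0$. If they started at the same vertex, then Lemma~\ref{lem:short} would give them the same sign. This proves the claim, and with it $n\ge2^m$.
\end{proof}

Rule (a) parallels the argument of \cite{ST}. If the vertices $u_j$ have equal colors, identify them. Then $T_j$ traversed backwards and followed by $P_{j+1}$ is an odd closed walk, and these closed walks are our layers. When they are oriented alternately, two consecutive layers differ by a closed walk of length $2q-2$, so they have the same winding number. For $q=3$ the layers are triangles and they differ by quadrangles.

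For $q=3$ we have $B=\Z_3$. So Lemma~\ref{lem:free} and Theorem~\ref{thm:main} are now proved for three colors.

\subsection{New abundant sets from old ones}\label{sect:closure}

We will join the vertices of a free set in pairs and look for another free set on the connecting walks. The colors on such a walk may depend on the whole precoloring, not only on the colors of its ends. The next lemma removes this dependence. It is essentially due to Kerr and Li \cite{KL} and rests on the Sauer-type bound of Karpovsky and Milman \cite{KM}. We include a proof.

\begin{lemma}\label{lem:split}
For nonempty finite sets $\Omega,\Sigma$ with $|\Omega|\ge2$ there is $\eta>0$ with the following property. For every nonempty finite set $I$ and every map $F:\Omega^I\to\Sigma^I$ there are $J\subseteq I$ with $|J|\ge\eta|I|$ and $g:\Omega\to\Sigma$ such that each $\omega\in\Omega^J$ has an extension $\omega'\in\Omega^I$ with $F(\omega')_i=g(\omega_i)$ for all $i\in J$.
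\end{lemma}

\begin{proof}
Put $a=|\Omega|$ and $b=|\Sigma|$. A family $\FF\subseteq\Omega^I$ \emph{shatters} $J$ if its projection to $\Omega^J$ is onto. Let $\sh(\FF)$ be the number of shattered sets. We first show
\begin{equation}\label{eq:sauer}
|\FF|\le(a-1)^{|I|}\,\sh(\FF).
\end{equation}
Split $\FF$ according to the value of a coordinate $i$, and then delete this coordinate, obtaining families $\FF_x$ ($x\in\Omega$). A set shattered by some $\FF_x$ is shattered by $\FF$. If it is shattered by all of them, then $\FF$ also shatters its union with $\{i\}$. Hence $\sum_x\sh(\FF_x)\le(a-1)\sh(\FF)$, and (\ref{eq:sauer}) follows by induction on $|I|$.

Fix $x\in\Omega$. For $\sigma\in\Sigma^I$ let $\FF$ consist of those $\omega$ for which $F(\omega)_i=\sigma_i$ whenever $\omega_i=x$. If $\sigma$ is uniformly random, then the expected size of $\FF$ is $(a-1+1/b)^{|I|}$. So for some $\sigma$ inequality (\ref{eq:sauer}) gives
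$$\sh(\FF)\ge\left(1+\frac1{(a-1)b}\right)^{|I|}.$$
For a sufficiently small $\delta=\delta(a,b)>0$ this exceeds the number of subsets of $I$ of size at most $\delta|I|$. Therefore $\FF$ shatters a set $J_1$ of size at least $\delta|I|/b$ on which $\sigma$ is constant. Let $g(x)$ be this constant.

For each $\omega\in\Omega^{J_1}$ choose an extension $\omega'\in\FF$, and let $F_1(\omega)$ be the restriction of $F(\omega')$ to $J_1$. Then $F_1(\omega)_i=g(x)$ whenever $\omega_i=x$. Repeat the argument with $F_1$ and the next element of $\Omega$. After $a$ rounds we obtain the statement with $\eta=(\delta/b)^a$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $A$ be abundant and $|A|\ge2$. One can choose for all $x,y\in A$ a walk $g_{xy}(0),\dots,g_{xy}(q-1)$ in $C_q$ from $x$ to $y$ so that each set
$$A_j=\{g_{xy}(j):x,y\in A\}\qquad(0\le j\le q-1)$$
with at least two elements is abundant.
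\end{lemma}

\begin{proof}
Let $S$ be an $A$-free set with $2\le|S|\le K/q$ in a graph of diameter at most $q-1$. Form $\lfloor|S|/2\rfloor$ disjoint ordered pairs from $S$, indexed by a set $I$. The two vertices of a pair can be given the same color, and this extends to a shortest path between them. So their distance is even by Lemma~\ref{lem:short}, and we can join the $i$th pair by a walk $P_i$ of length $q-1$.

Let $\Omega=A^2$, and let $\Sigma$ be the set of walks of length $q-1$ in $C_q$. Each $\omega\in\Omega^I$ is a precoloring of the pairs. Extend it within $\CC_K(G,L)$ to all the walks $P_i$, and let $F(\omega)_i$ be the image of $P_i$. Lemma~\ref{lem:split} gives a nonempty set $J$ and walks $g_{xy}$, and $g_{xy}$ goes from $x$ to $y$.

Fix $j$ and consider the $j$th vertices of the walks $P_i$ with $i\in J$. By the choice of $J$, every pattern in $A_j^J$ appears on them in some member of $\CC_K(G,L)$. If $|A_j|\ge2$, then these vertices must be distinct, and they form an $A_j$-free set. Its size lies between $\eta\lfloor|S|/2\rfloor$ and $|S|$.

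There are finitely many choices for the walks $g_{xy}$. So one choice occurs for arbitrarily large values of $|S|/\log n$, and this choice satisfies the lemma.
\end{proof}

\subsection{Wide sets lead to periodic sets}\label{sect:rigid}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
Suppose that a wide set is abundant, and let $r\ge3$ be the maximum of $r(A)$ over the abundant sets $A$. Call an increasing sequence $(x_i)_{i\in\Z}$ of integers \emph{alternating} if $x_{i+1}-x_i$ is odd and $x_{i+r}=x_i+q$ for all $i$.

We use the maximality of $r$ as follows. Let $(p_i)$ and $(m_i)$ be alternating sequences whose residues lie in the same abundant set. Consecutive terms of either sequence lie in different blocks of this set, and adding $q$ moves a block at most $r$ blocks ahead. So every block contains exactly one term of each sequence. Hence there is an integer $s$, the \emph{shift} of the two sequences, such that
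\begin{equation}\label{eq:shift}
p_i\equiv m_{i+s}\pmod2\quad\mbox{and}\quad m_{i+s-1}<p_i<m_{i+s+1}\quad\mbox{for all }i.
\end{equation}

Take an abundant set $A$ with $r(A)=r$ and an alternating sequence $(x_i)$ with residues in $A$, and apply Lemma~\ref{lem:closure}. Lift the walks $g_{x_ix_{i-1}}$ and $g_{x_ix_{i+1}}$ to walks $p_i(j)$ and $m_i(j)$ on the integers, with steps $\pm1$ and starting at $x_i$. (The subscripts of $g$ are taken modulo $q$.) The numbers $x_{i-1}+q-x_i$ and $x_{i+1}-q-x_i$ are even and have absolute value less than $q$. So Lemma~\ref{lem:short} gives
$$p_i(q-1)=x_{i-1}+q=x_{i+r-1},\qquad m_i(q-1)=x_{i+1}-q=x_{i-r+1}.$$
Comparing with both ends of the walks, we get
$$x_{i-1}+j<p_i(j)\le x_i+j,\qquad x_i-j\le m_i(j)<x_{i+1}-j.$$
Moreover, $p_i(j)$ and $m_i(j)$ have the parity of $x_i+j$. Thus for every $j$ the sequences $(p_i(j))_i$ and $(m_i(j))_i$ are alternating, and their residues lie in the abundant set $A_j$. Their shift $s(j)$ is even, with $s(0)=0$ and $s(q-1)=2r-2$.

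Choose $j$ with $s(j+1)>s(j)$ and write $s=s(j)$. Since $s(j+1)\ge s+2$, we see from (\ref{eq:shift}) that
$$p_i(j)<m_{i+s+1}(j)\quad\mbox{and}\quad p_i(j+1)>m_{i+s+1}(j+1)\quad\mbox{for all }i.$$
The difference of two walks changes by at most two in a step, so $m_{i+s+1}(j)=p_i(j)+1$. Putting $y_i=p_i(j)$, we have found an alternating sequence such that the residues of all the numbers $y_i$ and $y_i+1$ form an abundant set $A'$.

Now apply Lemma~\ref{lem:closure} to $A'$. The walk from $y_i+1$ to $y_i$ increases in every step, and the walk from $y_i$ to $y_i+1$ decreases in every step. So for each $0\le j\le q-1$ the alternating sequences $(y_i+1+j)$ and $(y_i-j)$ have their residues in a common abundant set.

Let $2t=\min_i(y_{i+2}-y_i)$. Then $t$ is an integer with $1\le t<q$, and we may take $j=t$. By (\ref{eq:shift}) there is an odd $s$ such that
$$y_{i+s-1}<y_i+2t+1<y_{i+s+1}\quad\mbox{for all }i.$$
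At an index where the minimum is attained, the second inequality gives $s>1$, so $s\ge3$. The first inequality now gives $y_{i+2}-y_i\le2t$ for all $i$. Hence $y_{i+2}-y_i=2t$ for all $i$, and $2q=y_{2r}-y_0=2rt$.

As $q$ is odd, $2t\Z_q=t\Z_q$. So the abundant set $A'$ contains $y_0+\{0,1\}+t\Z_q$, where $q=rt$ and $r\ge3$. This contradicts Lemma~\ref{lem:layers}.
\end{proof}

\section{Graphs of diameter $q$}\label{sect:hard}

We prove Theorem~\ref{thm:hard} in two steps. We first construct hard instances in which each vertex has its intended colors in a set of a special form. Then we show that such an instance can be placed in a graph of small diameter. Recall that $q=2k+1$, so $k+1=-k$ in $\Z_q$.

\begin{lemma}\label{lem:sat}
From a 3-SAT formula one can construct in polynomial time a graph $G_0$ and a function $s:V(G_0)\to\{0,\dots,k\}$ with the following properties. If $G_0$ has a coloring, then the formula is satisfiable. If the formula is satisfiable, then $G_0$ has a coloring $f$ with $f(v)\in\{\pm s(v),\pm(s(v)+1)\}$ for all $v$.
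\end{lemma}

\begin{proof}
Start with a $q$-cycle $c_0c_1\dots c_{q-1}$. All cycles and paths added below consist of new vertices, apart from the points where they are attached.

For each variable add a $q$-cycle through $c_{k+1}$. Its two vertices at distance $k$ from $c_{k+1}$ represent the two literals of the variable. For each clause $\ell_1\vee\ell_2\vee\ell_3$ put $h_0=c_k$ and $h_3=c_{k+1}$. Add two $q$-cycles through $c_0$, and choose on them vertices $h_1$ and $h_2$, respectively, at distance $k$ from $c_0$. For $i=1,2,3$ add a vertex $z_i$ adjacent to $\ell_i$, and join it to $h_{i-1}$ and to $h_i$ by paths of length $k$.

On the cycles through $c_0$ let $s$ be the distance from $c_0$. On the cycle of a variable let it be $k$ minus the distance from $c_{k+1}$. On a path starting at $z_i$ let it be the distance from $z_i$. All these distances are measured along the cycle or path in question, and the definitions agree at the points of attachment.

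Let $f$ be a coloring. Every $q$-cycle has winding number $\pm1$, so it is mapped bijectively to $C_q$, and we may assume $f(c_i)=i$. The two literals of a variable then get the colors $0$ and $1$. Call the one of color $1$ true. Also, $f(h_i)=\pm k$ for all $i$. No walk of length $k$ in $C_q$ leads from $1$ to $k$, since no integer of absolute value at most $k$ is congruent to $k-1$ modulo $q$ and to $k$ modulo $2$. Likewise, none leads from $-1$ to $-k$. If $\ell_i$ is false, then $f(z_i)=\pm1$, and therefore $f(h_{i-1})=f(h_i)$. As $f(h_0)\ne f(h_3)$, each clause has a true literal.

Conversely, take a satisfying assignment. Put $f(c_i)=i$ and color the cycles of the variables so that the true literals get color $1$. In each clause select a true literal $\ell_j$, and color its two cycles so that $f(h_i)=k$ for $i<j$ and $f(h_i)=-k$ for $i\ge j$. If $\ell_i$ is true, color each path starting at $z_i$ by $0,\sigma,\dots,k\sigma$, with the sign $\sigma=\pm1$ required by its other end. If $\ell_i$ is false, then $h_{i-1}$ and $h_i$ have the same color, say $(k+1)\sigma$, and we color both paths by $\sigma,2\sigma,\dots,(k+1)\sigma$. This is a coloring of the required form.
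\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
The problem is clearly in NP. Take $G_0$ and $s$ from Lemma~\ref{lem:sat}, and let $V=V(G_0)$. We build an auxiliary graph with \emph{rows} $V\times\{0,1\}$ and \emph{columns} $V$. The rows $(u,0)$ and $(u,1)$ are \emph{partners}. Each column $v$ has a vertex $b_v$. For each row $\rho$ and column $v$ take a path $p_0(\rho,v),\dots,p_k(\rho,v)$ with $p_k(\rho,v)=b_v$ and all other vertices new. Join $p_0(\rho,v)$ to $p_0(\bar\rho,v')$ whenever $\rho$ and $\bar\rho$ are partners, for all columns $v,v'$. Finally, obtain $G$ by adding $G_0$ and identifying each $u\in V$ with $p_{s(u)}((u,0),u)$.

Every vertex of $G$ lies on one of the paths. If $i\le j$, then we can walk from $p_i(\rho,v)$ to $p_j(\rho',v')$ through $p_0(\rho,v)$, $p_0(\bar\rho,v')$ and $b_{v'}$. This takes $i+1+k+(k-j)\le q$ steps, so $G$ has diameter at most $q$.

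If $G$ has a coloring, then so does $G_0$, and the formula is satisfiable. Suppose conversely that the formula is satisfiable, and let $f$ be as in Lemma~\ref{lem:sat}. For each $u\in V$ fix a representation
$$f(u)=\sigma_u(s(u)+1)\quad\mbox{or}\quad f(u)=-\sigma_us(u),\qquad\sigma_u\in\{-1,1\}.$$
In the first case call the row $(u,0)$ \emph{high} and its partner \emph{low}, and in the second case do the opposite. Give $p_i(\rho,v)$ the color $\sigma_v(i+1)$ if $\rho$ is high and the color $-\sigma_vi$ if $\rho$ is low.

The two rules agree at $b_v$, because $k+1=-k$, and they agree with $f$ on $V$. The paths are properly colored. An edge between partner rows joins a vertex of color $0$ to a vertex of color $\pm1$. So we have a coloring of $G$.
\end{proof}

\section{Open problems}\label{sect:open}

Theorems~\ref{thm:main} and \ref{thm:hard} locate the NP-complete cases under a standard assumption, but they do not give the exact complexity of the other cases. Even a constant bound in Lemma~\ref{lem:free} would only reduce the running time of our algorithm to $n^{O(\log n)}$, so a positive answer to the following question seems to need a further idea.

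\begin{problem}
Can $C_q$-colorability be decided in polynomial time for graphs of diameter at most $q-1$? In particular, is this so for $q=3$?
\end{problem}

Winding numbers are also defined, and vanish on quadrangles, for homomorphisms to circular cliques of circular chromatic number less than four.

\begin{problem}
For each circular clique $H$ with $2<\chi_c(H)<4$, what is the smallest $d$ such that the homomorphism problem to $H$ is NP-complete for graphs of diameter at most $d$?
\end{problem}

\end{document}
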